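\documentclass[a4paper]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{eucal}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\Nil}{\mathrm{coAlg}^{\mathrm{dp},\mathrm{nil}}}
\newcommand{\Dp}{\mathrm{coAlg}^{\mathrm{dp}}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\cFil}{\widehat{\mathrm{Fil}}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Tot}{\operatorname{Tot}}
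\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\indec}{\operatorname{indec}}
\newcommand{\prim}{\operatorname{prim}}
\newcommand{\triv}{\operatorname{triv}}
\newcommand{\cofree}{\operatorname{cofree}}
\newcommand{\Com}{\mathbf{Com}}

\begin{document}

\title{Koszul duality beyond nilcomplete algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Heuts proved that Koszul duality identifies the nilcomplete algebras over an operad with the conilcomplete divided power coalgebras over its bar construction. We extend this equivalence to all divided power coalgebras, which correspond to adically filtered algebras, and we locate the conilpotent coalgebras of Francis--Gaitsgory within it. For Koszul operads in characteristic zero, for the associative operad over any base, and for the $p$-local spectral Lie operad, conilpotent coalgebras form a full subcategory of all coalgebras, cut out by a condition in the homotopy category. In characteristic zero this is the Koszul case of a conjecture of Gaitsgory--Rozenblyum. Over the integers or the sphere, full faithfulness fails for the spectral Lie operad and for $\mathbf{E}_n$ with $n \geq 2$; these operads do not even have good completion.
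\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The derived indecomposables of a Lie algebra form a cocommutative coalgebra, and those of an associative algebra form a coassociative one. These observations underlie the dualities of Quillen \cite{quillen} and Moore \cite{moore}, which Ginzburg--Kapranov \cite{GK} and Getzler--Jones \cite{GJ} extended to algebras over an operad $\cO$ and coalgebras over its bar construction $B\cO$. In a stable $\infty$-category $\cC$ there are two candidates for the coalgebra side. They are related by left adjoint functors
\[
\Alg_{\cO}(\cC) \xrightarrow{\indec^{\mathrm{nil}}} \Nil_{B\cO}(\cC) \xrightarrow{\ \gamma\ } \Dp_{B\cO}(\cC).
\]
The middle term consists of the \emph{conilpotent} divided power coalgebras, whose comultiplication takes values in a direct sum of extended powers. The last term consists of all divided power coalgebras, for which the sum is replaced by a product.

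Francis and Gaitsgory \cite[Conjecture 3.4.5]{FG} predicted that the first functor becomes an equivalence when restricted to pronilpotent algebras. Heuts \cite{H} refuted this. He proved instead that the composite restricts to an equivalence between nilcomplete algebras and conilcomplete coalgebras, and that neither subcategory can be enlarged. Many coalgebras lie outside this equivalence, for instance the trivial Lie coalgebra on a rational vector space of countably infinite dimension \cite[Section 12]{H}. Nor does it describe the middle term, which is the subject of the original conjecture. Gaitsgory and Rozenblyum conjectured, in characteristic zero, that $\gamma$ is fully faithful \cite[Chapter 6, \S 2.8]{GR}. This is left open in \cite[Section 2 and Remark 11.2]{H} even for cocommutative coalgebras over $\mathbb{Q}$.

We describe both $\infty$-categories of coalgebras in terms of algebras. Call a complete filtered $\cO$-algebra \emph{adic} if its associated graded is free on its weight one part.

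\begin{theorem*}[Theorems \ref{thm:adic}, \ref{thm:main} and \ref{thm:examples}]
For every operad $\cO$, Heuts' equivalence extends to an equivalence between adic $\cO$-algebras and all divided power $B\cO$-coalgebras.

Suppose that $\cO$ is a Koszul operad in characteristic zero, or the associative operad in any $\cC$, or the spectral Lie operad in a $p$-local $\cC$. Then $\gamma$ is fully faithful, and a coalgebra lies in its image if and only if it is conilpotent in the homotopy category of $\cC$. Thus the conilpotent coalgebras of Francis--Gaitsgory are equivalent to an explicit full subcategory of adic algebras.
\end{theorem*}

The first assertion follows rather formally from Koszul duality in pronilpotent categories \cite{FG,H}, and the second is the main point of the paper. Over a field it says that conilpotence, a priori an infinite hierarchy of coherence data, is a property of homology groups. We also show that a hypothesis is needed for the most familiar operads, and that adic algebras cannot be replaced by algebras or by towers of nilpotent algebras.

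\section{Main results}
\label{sec:main}

We use the conventions of \cite{H}. Thus $\cC$ is a stable, presentably symmetric monoidal $\infty$-category, and $\cO$ is an operad in $\cC$ with $\cO(0)=0$ and $\cO(1)=\mathbf{1}$. Put $\cQ = B\cO$. The cobar construction of $\cQ$ is again $\cO$ \cite[Theorem 3.4]{H}. For a symmetric sequence $M$ write
\[
D_n^M(Y) = (M(n) \otimes Y^{\otimes n})_{h\Sigma_n}.
\]
The functor $Q = \bigoplus_n D_n^{\cQ}$ is a comonad on $\cC$, and $\Nil_{\cQ}(\cC)$ is its $\infty$-category of coalgebras. The formal product $\widehat{Q} = \prod_n D_n^{\cQ}$ is a comonad on $\mathrm{Pro}(\cC)$, and $\Dp_{\cQ}(\cC)$ consists of the $\widehat{Q}$-coalgebras whose underlying pro-object is constant \cite[Definition A.4]{H}. Such a coalgebra has comultiplications $\delta_n\colon Y \to D_n^{\cQ}(Y)$. The functor $\gamma$ is induced by the map from the sum to the product.

Write $\indec = \gamma \circ \indec^{\mathrm{nil}}$, and write $\prim$ and $\prim^{\mathrm{nil}}$ for the right adjoints of $\indec$ and $\indec^{\mathrm{nil}}$. The underlying object of $\indec X$ is $\cot X$, where $\cot$ is left adjoint to the trivial algebra functor $\triv$. Let $\tau_n\cO$ be the quotient of $\cO$ by its operations of arity greater than $n$. By \cite[Theorem 2.1]{H}, the unit of the pair $(\indec,\prim)$ is the \emph{nilcompletion}
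\[
X \to \varprojlim_n \tau_n\cO \circ_{\cO} X,
\]
and the counit is the dual \emph{conilcompletion}. The operad has \emph{good completion} if all trivial algebras are nilcomplete.

Let $\cFil(\cC)$ be the $\infty$-category of filtered objects $F^1 \leftarrow F^2 \leftarrow \cdots$ with $\varprojlim_i F^i = 0$, equipped with the completed Day convolution. The functor $F^1\colon \Alg_{\cO}(\cFil(\cC)) \to \Alg_{\cO}(\cC)$ has a left adjoint $\ad$, the completed adic filtration.

\begin{definition}
An algebra $A \in \Alg_{\cO}(\cFil(\cC))$ is \emph{adic} if the natural map of graded algebras $\mathrm{free}_{\cO}(\gr^1 A) \to \gr A$ is an isomorphism. We write $\Alg^{\mathrm{ad}}_{\cO}(\cC)$ for the full subcategory of adic algebras.
\end{definition}

\begin{theorem}
\label{thm:adic}
For every $\cO$ there is an equivalence of $\infty$-categories
\[
\Phi\colon \Alg^{\mathrm{ad}}_{\cO}(\cC) \xrightarrow{\simeq} \Dp_{\cQ}(\cC),
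\]
and the underlying object of $\Phi(A)$ is $\gr^1 A$. The functor $\ad$ takes values in adic algebras, and we have $\Phi \circ \ad \simeq \indec$ and $\prim \circ\, \Phi \simeq F^1$.
\end{theorem}

In particular $\ad$ embeds the nilcomplete algebras in the adic ones, and the restriction of $\Phi$ to this subcategory is Heuts' equivalence.

We now turn to $\gamma$. Write $[T,X]$ for the group of homotopy classes of maps. A cosimplicial object $X^\bullet$ of the homotopy category $h\cC$ is \emph{$s$-acyclic} if the cohomotopy groups $\pi^j[T,X^\bullet]$ vanish for all $j \leq s$ and all $T \in \cC$. Let $\cQ^{\circ\bullet}$ be the cosimplicial symmetric sequence that computes the cobar construction of $\cQ$, and put
\[
Q^j_c(W) = D_c^{\cQ^{\circ j}}(W), \qquad \text{so that} \qquad Q^j W = \bigoplus_{c \geq 1} Q^j_c(W).
\]

\begin{definition}
\label{def:finite}
The operad $\cO$ is \emph{cobar-finite} if for every $s$ there is a number $c(s)$ such that $Q^\bullet_c(W)$ is $s$-acyclic for all $c > c(s)$ and all $W \in \cC$.
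\end{definition}

Informally, the cogenerators of $\cQ$, its corelations and each of its higher syzygies occur in finitely many arities.

\begin{theorem}
\label{thm:main}
If $\cO$ is cobar-finite, then $\gamma$ is fully faithful. Moreover, the following are equivalent for $Y \in \Dp_{\cQ}(\cC)$:
\begin{itemize}
\item[(a)] $Y$ lies in the essential image of $\gamma$.
\item[(b)] The $\delta_n$ are the components of a map $Y \to QY$ which makes $Y$ a coalgebra for the comonad induced by $Q$ on $h\cC$.
\end{itemize}
If $\cC$ is compactly generated, they are also equivalent to:
\begin{itemize}
\item[(c)] For every map $f\colon T \to Y$ from a compact object, $\delta_n f$ is null for all sufficiently large $n$.
\end{itemize}
\end{theorem}

Call an adic algebra $A$ \emph{conilpotent} if $\Phi(A)$ satisfies (b). The two theorems combine to give a corrected form of the Francis--Gaitsgory conjecture, in which the coalgebra side is left as it was.

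\begin{corollary}
\label{cor:FG}
If $\cO$ is cobar-finite, then $\Nil_{\cQ}(\cC)$ is equivalent to the $\infty$-category of conilpotent adic $\cO$-algebras. Under this equivalence $\indec^{\mathrm{nil}}$ corresponds to $\ad$ and $\prim^{\mathrm{nil}}$ to $F^1$. The unit and counit of $(\indec^{\mathrm{nil}},\prim^{\mathrm{nil}})$ are the nilcompletion and the conilcompletion.
\end{corollary}

An operad $\cP$ in graded vector spaces is \emph{Koszul} if, for every $c$, the homology of its simplicial bar construction $\cP^{\circ\bullet}(c)$ is concentrated in simplicial degree $c-1$. This is the usual notion for binary quadratic operads \cite{fresse}. Examples are the commutative operad, the Lie operad and the homology of $\mathbf{E}_n$ \cite{GK,GJ}. The \emph{spectral Lie operad} is the cobar construction of the cocommutative cooperad \cite{ching}.

\begin{theorem}
\label{thm:examples}
The operad $\cO$ is cobar-finite in each of the following cases:
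\begin{itemize}
\item[(1)] $\cO$ is the associative operad and $\cC$ is arbitrary.
\item[(2)] $\cC$ is linear over a field $k$ of characteristic zero, and $\cO$ is induced from an operad in $\Mod_k$ whose homotopy operad is Koszul.
\item[(3)] $\cO$ is the spectral Lie operad and all but finitely many primes are invertible in $\cC$.
\end{itemize}
\end{theorem}

For any operad, full faithfulness of $\gamma$ implies good completion. Indeed, it gives $\prim^{\mathrm{nil}} \simeq \prim \circ\, \gamma$, and the unit of $(\indec^{\mathrm{nil}},\prim^{\mathrm{nil}})$ is invertible on trivial algebras because $\indec^{\mathrm{nil}}$ sends these to cofree coalgebras. So we have
\begin{equation}
\label{eq:implications}
\text{cobar-finite} \ \Longrightarrow\ \gamma \text{ is fully faithful} \ \Longrightarrow\ \text{good completion}.
\end{equation}
The next two results show that our hypotheses are sharp in the basic cases.

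\begin{theorem}
\label{thm:formal}
Let $\cC = \Mod_k$ with $k$ a field of characteristic zero, and suppose that the cooperad $\cQ$ is formal. Then the three conditions in \eqref{eq:implications} are equivalent.
\end{theorem}

\begin{theorem}
\label{thm:integral}
Let $\cC = \Mod_R$, where $R$ is a connective commutative ring spectrum such that infinitely many primes are non-units in $\pi_0 R$. Let $\cO$ be the spectral Lie operad, or the nonunital $\mathbf{E}_n$-operad with $2 \leq n \leq \infty$. Then the trivial algebra on $\Sigma^{-1}R$ is not nilcomplete. Hence $\cO$ does not have good completion and $\gamma$ is not fully faithful.
\end{theorem}

This applies to $R = \mathbb{Z}$ and $R = \mathbb{S}$, and it answers negatively the question in \cite[Section 13]{H} of whether the $\mathbf{E}_n$-operads always have good completion. For the spectral Lie operad over a connective $R$ the answer is now complete: each condition in \eqref{eq:implications} holds if and only if almost all primes are units in $\pi_0 R$.

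One might hope to repair the conjecture of Francis--Gaitsgory without filtrations, by using towers of nilpotent algebras. The limit $\varprojlim_n \Alg_{\tau_n\cO}(\cC)$ is equivalent to the $\infty$-category of \emph{weakly conilpotent} coalgebras. These are the $Y$ whose image in $\Dp_{B(\tau_n\cO)}(\cC)$ lies in the essential image of $\indec_{\tau_n\cO}$ for every $n$ \cite[Proposition 13.16]{H}. Whether conilpotent coalgebras are weakly conilpotent is left open in \cite[Remark 13.15]{H}. They need not be.

\begin{proposition}
\label{prop:example}
Let $\cO$ be the associative operad over any field. There is a two-dimensional conilpotent coalgebra that is not weakly conilpotent. In particular, $\indec^{\mathrm{nil}}$ is not essentially surjective.
\end{proposition}

\begin{remark}
Two questions remain open. We do not know whether good completion implies full faithfulness of $\gamma$ for arbitrary operads. We also do not treat $\mathbf{E}_n$ with $n \geq 2$ when the set of non-invertible primes is finite and nonempty.
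\end{remark}

\begin{remark}
Definition \ref{def:finite} is an operadic relative of Positselski's notion of a weakly finitely Koszul coalgebra. He shows that this notion governs the homological full faithfulness of the inclusion of comodules into modules \cite{positselski}, which is a linear antecedent of Theorems \ref{thm:main} and \ref{thm:formal}. Relatives of Theorem \ref{thm:adic} are the complete cobar construction of Le Grignou--Lejay \cite{LGL} and Matsuoka's filtered duality for $\mathbf{E}_n$-algebras \cite{matsuoka}.

Good completion was known for the associative operad and for classical Koszul operads in characteristic zero \cite[Chapter 6, Theorem 2.9.4]{GR}, \cite[Section 13]{H}. For the $p$-local spectral Lie operad it was announced by Brantner, Hahn, Heuts and Yuan \cite[Remark 13.2]{H}. Under this hypothesis Heuts shows that $\gamma$ is fully faithful on the image of $\indec^{\mathrm{nil}}$ \cite[Remark 11.2]{H}; by Proposition \ref{prop:example} that image can be a proper subcategory.

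Petersen, Roca i Lucio and Yalin \cite{PRY} give point-set models for Heuts' theorem over a field. They construct the first operad without good completion, as well as counterexamples to full faithfulness for some of the comparison functors between categories of coalgebras. They also explain, citing work of Chen, that $\Nil_{\cQ}(\Mod_k)$ is in general not the localization of strict conilpotent coalgebras at the quasi-isomorphisms.
\end{remark}

\section{Adic algebras}
\label{sec:adic}

Write $\Fil(\cC)$ for the $\infty$-category of all filtered objects $F^1 \leftarrow F^2 \leftarrow \cdots$, with its nonunital Day convolution. For $Y \in \cC$ let $Y(n)$ be the filtered object with $F^i = Y$ for $i \leq n$ and $F^i = 0$ for $i > n$. The functor $Y \mapsto Y(1)$ is left adjoint to $F^1$. Both $F^1\colon \Fil(\cC) \to \cC$ and the completion $\Fil(\cC) \to \cFil(\cC)$ are nonunital symmetric monoidal and preserve colimits. They therefore induce functors on algebras and coalgebras that commute with $\indec$. A subscript $1$ will denote the full subcategory of coalgebras whose underlying filtered object has the form $Y(1)$.

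\begin{lemma}
\label{lem:weightone}
The functor $F^1$ and the completion induce equivalences
\[
\Dp_{\cQ}(\cC) \xleftarrow{\simeq} \Dp_{\cQ}(\Fil(\cC))_1 \xrightarrow{\simeq} \Dp_{\cQ}(\cFil(\cC))_1.
\]
\end{lemma}
\begin{proof}
By \cite[Theorem 7.1]{H}, the $\infty$-category of divided power coalgebras is built by pullbacks and a sequential limit from $\infty$-categories of objects $Y$ equipped with a single map $Y \to D_n^M(Y)$. It suffices to treat these. The object $D_n^M(Y(1)) = (D_n^M Y)(n)$ is complete, and the map
\[
F^1\colon \Map\bigl(Y'(1), (D_n^M Y)(n)\bigr) \to \Map(Y', D_n^M Y)
\]
is an equivalence for all $Y$ and $Y'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adic}]
The $\infty$-category $\cFil(\cC)$ is the limit of its quotients consisting of the filtered objects with $F^i = 0$ for $i>n$. The kernel of the map from the $n$th quotient to the previous one consists of the objects $Y(n)$, and these tensor to zero with everything in the $n$th quotient. So $\cFil(\cC)$ is \emph{pronilpotent} in the sense of \cite[Definition 14.10]{H}. In such a category $\indec$ is an equivalence \cite[Theorem 14.13]{H}, so
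\[
\indec\colon \Alg_{\cO}(\cFil(\cC)) \xrightarrow{\simeq} \Dp_{\cQ}(\cFil(\cC)).
\]
The same holds for positively graded objects \cite[Theorem 14.15]{H}, so $\cot$ is conservative on graded algebras. Applying $\cot$ to the map $\mathrm{free}_{\cO}(\gr^1 A) \to \gr A$ gives the inclusion of the weight one part of $\gr \cot A$. Hence $A$ is adic if and only if $\cot A \simeq (\gr^1 A)(1)$. Together with Lemma \ref{lem:weightone} this defines the equivalence $\Phi$.

Let $\ad'$ be the left adjoint of $F^1\colon \Alg_{\cO}(\Fil(\cC)) \to \Alg_{\cO}(\cC)$, so that $\ad$ is the completion of $\ad'$. The unit $X \to F^1\ad' X$ is an isomorphism for free algebras, and therefore for all algebras, since both sides preserve sifted colimits. Comparing right adjoints gives $\cot \ad' X \simeq (\cot X)(1)$. So $\ad X$ is adic, and
\[
\Phi(\ad X) \simeq F^1 \indec(\ad' X) \simeq \indec(F^1 \ad' X) \simeq \indec X.
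\]
Passing to right adjoints gives $\prim \circ\, \Phi \simeq F^1$.
\end{proof}

\section{Cobar complexes in the homotopy category}
\label{sec:cobar}

The right adjoint of $\gamma$ is computed by a completed cobar complex, and in this section we compare that complex with the uncompleted one. The comparison has to survive applying the nonlinear functor $Q$, which does not commute with totalizations. For this reason we aim for chain homotopy equivalences in the additive category $h\cC$, and not merely for equivalences on totalizations.

\begin{lemma}
\label{lem:split}
Let $K^0 \to K^1 \to \cdots$ be a cochain complex in $h\cC$ such that $[T,K^\bullet]$ is exact in degrees $\leq s$ for every $T$. Then there are maps $h\colon K^{j+1} \to K^j$, for $j \leq s$, with $dh + hd = 1$ in degrees $\leq s$. If the hypothesis holds for all $s$, then $K^\bullet$ is contractible.
\end{lemma}
\begin{proof}
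Monomorphisms in a triangulated category split. Exactness in degree $0$ thus gives $K^1 = K^0 \oplus Z^1$. Exactness in degree $1$ says that $Z^1 \to K^2$ is a monomorphism, so $K^2 = Z^1 \oplus Z^2$. Continue inductively.
\end{proof}

In particular, direct sums of $s$-acyclic cosimplicial objects are $s$-acyclic. So are retracts and degreewise split extensions of such objects.

To treat conditions (b) and (c) of Theorem \ref{thm:main} together, let $\cH$ be one of the following two additive categories, each of which comes with a class of \emph{test objects}.
\begin{itemize}
\item[(i)] $\cH = h\cC$, and every object is a test object.
\item[(ii)] $\cC$ is compactly generated, and the test objects are the compact ones. The objects of $\cH$ are those of $\cC$. A morphism $X \to X'$ is a natural transformation $[-,X] \to [-,X']$ of functors on $h\cC^{\omega}$.
\end{itemize}
In case (ii), $\cH$ is the full image of the restricted Yoneda functor $\cC \to \mathrm{Ind}(h\cC^{\omega})$, which preserves filtered colimits. An endofunctor of $\cC$ that preserves filtered colimits induces an endofunctor of $\cH$: restrict it to $h\cC^\omega$ and extend by filtered colimits. This construction respects composition and natural transformations. So in both cases the functors $D_n^M$ act on $\cH$, and $Q$ is a comonad on $\cH$. Sums and products in $\cC$ remain sums and products in $\cH$. We write $\Delta$, $\varepsilon$ and $\eta$ for the comultiplication, counit and coaugmentation of $Q$.

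Let $(Z,\delta)$ be a $Q$-coalgebra in $\cH$. Put
\[
A^j = Q^j Z = \bigoplus_{c} Q^j_c(Z), \qquad E^j = \prod_c Q^j_c(Z),
\]
and call $c$ the \emph{arity}. The $A^j$ form a cosimplicial object $A_0^\bullet$. Its zeroth coface is $\eta\colon A^j \to QA^j$, its inner cofaces are given by $\Delta$, its last coface is $Q^j\delta$, and its codegeneracies are given by $\varepsilon$. All of these maps preserve arity, apart from the last coface. That one does not lower arity, and its arity preserving part is $Q^j\eta$. Hence all of them extend to the products, and we obtain a map of cosimplicial objects $A_0^\bullet \to E_0^\bullet$. Both sides are filtered by arity, with layers $Q^\bullet_c(Z)$. Similarly, the identity $QA^j = A^{j+1}$ extends to a map
\[
\theta\colon QE^j \to E^{j+1},
\]
whose component in arity $c$ factors through $Q\bigl(\prod_{c' \leq c} Q^j_{c'}(Z)\bigr)$.

For $m \geq 1$ we define cosimplicial objects with terms $A_m^j = Q^m A^j$ and $E_m^j = Q^m E^j$. Their structure maps are obtained by applying $Q^m$ to those above, except that the zeroth cofaces are
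\[
Q^m A^j \xrightarrow{Q^{m-1}\Delta} Q^m Q A^j = Q^m A^{j+1}, \qquad
Q^m E^j \xrightarrow{Q^{m-1}\Delta} Q^m Q E^j \xrightarrow{Q^m\theta} Q^m E^{j+1}.
\]
The cosimplicial identities for $E_m^\bullet$ reduce to identities between maps into the products $E^j$, and these can be checked one factor at a time. We obtain maps $A_m^\bullet \to E_m^\bullet$, natural in the coalgebra $Z$. Note that $A_m^\bullet$ is the result of applying $Q^{m-1}$ to the standard resolution $Z \to Q^{\bullet+1}Z$. It is therefore split, with coaugmentation $Q^{m-1}\delta$.

\begin{proposition}
\label{prop:cofree}
Let $\cO$ be cobar-finite, and let $Z = QV$ be a cofree coalgebra. For every $m \geq 0$, the map $A_m^\bullet \to E_m^\bullet$ induces a homotopy equivalence of the associated cochain complexes in $h\cC$.
\end{proposition}
\begin{proof}
We start with $m = 0$. Fix $s$ and $c \geq c(s)$. Let $A^\bullet_{>c} \subseteq A_0^\bullet$ and $E^\bullet_{>c} \subseteq E_0^\bullet$ be the parts of arity greater than $c$. We claim that both are $s$-acyclic.

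The complex $[T,E^\bullet_{>c}]$ is complete for the arity filtration, and its layers are exact in degrees $\leq s$. It is therefore exact in these degrees, by successive approximation. For $A^\bullet_{>c}$ we use that $Z$ is cofree. We have
\[
A^j = Q^{j+1}V = \bigoplus_e Q^{j+1}_e(V),
\]
and we call $e$ the \emph{total arity}. All structure maps are now induced by maps of symmetric sequences, so they preserve $e$. In total arity $e$ only the arities $c' \leq e$ occur. The part of $A^\bullet_{>c}$ of total arity $e$ is thus a finite, degreewise split extension of retracts of the objects $Q^\bullet_{c'}(Z)$ with $c' > c$. It is $s$-acyclic, and hence so is the sum over $e$. This proves the claim.

The quotients $A_0^\bullet/A^\bullet_{>c}$ and $E_0^\bullet/E^\bullet_{>c}$ coincide. So $\pi^j[T,A_0^\bullet] \to \pi^j[T,E_0^\bullet]$ is an isomorphism for $j < s$. Since $s$ was arbitrary, Lemma \ref{lem:split} shows that the mapping cone is contractible. This settles the case $m=0$.

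The category $h\cC$ is idempotent complete, as it is triangulated and has countable sums. The Dold--Kan correspondence, which matches chain homotopies with cosimplicial homotopies \cite[\S 3]{DP}, then shows that $A_0^\bullet \to E_0^\bullet$ is a cosimplicial homotopy equivalence in $h\cC$. Such equivalences are preserved by all functors, additive or not. In particular, for $M = \cQ^{\circ m}$ and every $r$, the mapping cone $K_r$ of
\[
D_r^M(A_0^\bullet) \to D_r^M(E_0^\bullet)
\]
has a contraction $h_r$.

Now let $m \geq 1$, and let $K$ be the mapping cone of $A_m^\bullet \to E_m^\bullet$. Since $Q^m = \bigoplus_r D_r^M$, we have $K = \bigoplus_r K_r$ in each degree. All structure maps other than the zeroth cofaces respect this decomposition. The transformation $Q^{m-1}\Delta$ comes from a map of symmetric sequences $M \to M \circ \cQ$. It therefore sends $D_r^M(X)$ into $\bigoplus_{r' \leq r} D_{r'}^M(QX)$, and by counitality its component with $r' = r$ is $D_r^M(\eta)$. Moreover, $\theta\eta$ is the zeroth coface of $E_0^\bullet$. It follows that the differential $d$ of $K$ is the sum of the differentials of the $K_r$ and a map that strictly lowers $r$.

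For $h = \bigoplus_r h_r$ we get $dh + hd = 1 + \nu$, where $\nu$ strictly lowers $r$. The series $\sum_i (-\nu)^i$ is finite on each summand, so it defines an inverse of $1+\nu$. Thus $K$ has a nullhomotopic automorphism and is contractible.
\end{proof}

\begin{proposition}
\label{prop:general}
Let $\cO$ be cobar-finite and let $(Z,\delta)$ be any $Q$-coalgebra in $\cH$. For every test object $T$ and every $m \geq 0$ we have $\pi^j[T,E_{m+1}^\bullet] = 0$ for $j>0$. The map $Q^m\delta$ identifies $[T,Q^m Z]$ with $\pi^0[T,E_{m+1}^\bullet]$.
\end{proposition}
\begin{proof}
The corresponding statement holds for the split object $A_{m+1}^\bullet$. So we must show that $[T,A_{m+1}^\bullet] \to [T,E_{m+1}^\bullet]$ is a quasi-isomorphism. The resolution $Z \to Q^{\bullet+1}Z$ is a diagram of coalgebras in $\cH$. By naturality it gives a map of first quadrant double complexes
\[
[T,A_{m+1}^j(Q^{i+1}Z)] \to [T,E_{m+1}^j(Q^{i+1}Z)].
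\]
For fixed $i$ this is a quasi-isomorphism, by Proposition \ref{prop:cofree}. For fixed $j$, the functors $A^j_{m+1}$ and $E^j_{m+1}$ depend only on the underlying object of $\cH$, where the resolution is split. So the two double complexes resolve $[T,A_{m+1}^\bullet(Z)]$ and $[T,E_{m+1}^\bullet(Z)]$, and the result follows.
\end{proof}

\section{Conilpotent coalgebras}
\label{sec:proof}

In this section we prove Theorem \ref{thm:main}. Write $U\colon \Nil_{\cQ}(\cC) \to \cC$ for the forgetful functor and $\cofree$ for its right adjoint. We recall a standard criterion for $U$ to preserve a totalization.

\begin{lemma}
\label{lem:limits}
Let $X^\bullet$ be a cosimplicial object of $\Nil_{\cQ}(\cC)$ and put $L = \Tot UX^\bullet$. If $Q^m L \to \Tot Q^m UX^\bullet$ is an isomorphism for every $m$, then $U\Tot X^\bullet \simeq L$.
\end{lemma}
\begin{proof}
Resolve each $X^j$ by the coalgebras $\cofree(Q^m UX^j)$ and interchange the two totalizations. This gives $\Tot X^\bullet = \Tot Z^\bullet$, where $Z^m = \cofree(\Tot Q^m UX^\bullet)$. By hypothesis $UZ^m \simeq \Tot Q^{m+1}UX^\bullet$. The splitting of $UX \to Q^{\bullet+1}UX$ is natural in $X$, so $UZ^\bullet$ is split with coaugmentation $L$. Finally, $U$ preserves $U$-split totalizations \cite[Theorem 4.7.3.5]{HA}.
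\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Clearly (a) implies (b), and (b) implies (c). If $Y$ satisfies (b), take $\cH$ as in case (i). If $Y$ satisfies (c), take $\cH$ as in case (ii) and define $\delta\colon Y \to QY$ in $\cH$ by $f \mapsto \sum_n \delta_n f$. This map is counital. It is coassociative because $[T,Q^2Y] \to \prod_c [T,Q^2_c(Y)]$ is injective for compact $T$ and $Y$ is a $\widehat{Q}$-coalgebra. In either case, $Y$ is a $Q$-coalgebra in $\cH$ with components $\delta_n$. Let $\gamma^R$ be the right adjoint of $\gamma$. We will show that the counit $\gamma\gamma^R Y \to Y$ is an isomorphism.

The coalgebra $Y$ is the totalization of the cofree $\widehat{Q}$-coalgebras on the pro-objects $\widehat{Q}^j Y$. By \cite[Lemma A.3]{H}, $\widehat{Q}^j Y$ is the formal product of the $Q^j_c(Y)$, so its limit in $\cC$ is $E^j$. For $Z \in \Nil_{\cQ}(\cC)$, the space of maps from $\gamma Z$ to the cofree $\widehat{Q}$-coalgebra on $\widehat{Q}^j Y$ is therefore
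\[
\Map_{\cC}(UZ,E^j) \simeq \Map(Z,\cofree E^j).
\]
By the Yoneda lemma, $\gamma^R Y = \Tot X^\bullet$ for a cosimplicial conilpotent coalgebra $X^\bullet$ with $X^j = \cofree E^j$. Its zeroth coface is adjoint to $\theta\colon QE^j \to E^{j+1}$. Its other structure maps are obtained by applying $\cofree$ to the corresponding maps between the $E^j$. Hence the image of $Q^m UX^\bullet$ in $\cH$ is the object $E^\bullet_{m+1}$ of the previous section.

Let $T$ be a test object. By Proposition \ref{prop:general}, the $E_2$-page of the Bousfield--Kan spectral sequence for maps from $T$ into $\Tot Q^m UX^\bullet$ is concentrated in cosimplicial degree zero. Therefore
\begin{equation}
\label{eq:tot}
[T,\Tot Q^m UX^\bullet] \to [T,Q^{m+1}Y] \quad \text{is injective, with image that of } Q^m\delta.
\end{equation}
Let $q\colon L = \Tot UX^\bullet \to QY$ be the projection, and put $u = \varepsilon q$. Since $\varepsilon\delta = 1$, the case $m=0$ of \eqref{eq:tot} shows that $u$ is an isomorphism and that $q = \delta u$ in $\cH$. Then $Q^m q = Q^m\delta \circ Q^m u$ in $\cH$. So \eqref{eq:tot} shows that $Q^m L \to \Tot Q^m UX^\bullet$ is an isomorphism for every $m$. By Lemma \ref{lem:limits} the underlying object of $\gamma^R Y$ is $L$. The underlying map of the counit is $u$, so the counit is an isomorphism and (a) holds.

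Finally, let $Z$ be a conilpotent coalgebra. We have just shown that the counit is invertible at $\gamma Z$. By the triangle identity, $\gamma$ inverts the unit $Z \to \gamma^R\gamma Z$. As $\gamma$ is conservative, this unit is an isomorphism. So $\gamma$ is fully faithful.
\end{proof}

\section{Cobar-finite operads}
\label{sec:finite}

We prove Theorems \ref{thm:examples} and \ref{thm:formal}. The functor $M \mapsto D_c^M(W)$ is additive. So $Q_c^\bullet(W)$ is $s$-acyclic as soon as the cochain complex of $\cQ^{\circ\bullet}(c)$ has a contraction in degrees $\leq s$ in the homotopy category of objects with $\Sigma_c$-action. Such a contraction is preserved by base change.

\subsection{The associative operad}

We may assume that $\cC$ is the $\infty$-category of spectra. Here $\cQ(n) \simeq \Sigma^{n-1}\Sigma^\infty_+\Sigma_n$ \cite[Section 13]{H}. So the normalized cochain complex of $\cQ^{\circ\bullet}(c)$ consists of finite sums of copies of $\Sigma^{c-1}\Sigma^\infty_+\Sigma_c$, and it vanishes above degree $c-1$. Homotopy classes of equivariant maps between such sums are matrices over $\mathbb{Z}[\Sigma_c]$. We may thus view it as a bounded complex of free $\mathbb{Z}[\Sigma_c]$-modules.

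The totalization of $\cQ^{\circ\bullet}(c)$ is $\cO(c) = \Sigma^\infty_+\Sigma_c$, and the spectral sequence computing its homology has a single row. So the cohomology of our complex is $\mathbb{Z}[\Sigma_c]$, placed in degree $c-1$. This module is projective, so the complex splits and has a contraction in degrees $\leq c-2$. This proves Theorem \ref{thm:examples}(1).

\subsection{Koszul operads}

We may assume that $\cC = \Mod_k$. By Maschke's theorem it suffices to show that $\pi^j\pi_*\cQ^{\circ\bullet}(c) = 0$ for $j \neq c-1$.

Call a complete $\mathbb{Z}$-filtered complex \emph{pure of level $a$} if each $\gr^w$ is concentrated in degree $w+a$. Such an object is a reindexed Whitehead filtration of its colimit, so its associated graded and its colimit have naturally isomorphic homotopy groups. Levels add under tensor products. The Whitehead filtration lifts $\cO$ to a filtered operad $\cO'$ which is pure of level $0$ and has associated graded $\pi_*\cO$. The Koszul condition says that $\cQ' = B\cO'$ is pure of level $c-1$ in arity $c$. The same then holds for each $\cQ'^{\circ j}$.

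It therefore suffices to consider $\gr^w \cQ'^{\circ\bullet}(c)$. This cosimplicial object is concentrated in degree $w+c-1$, and its totalization $\gr^w\cO'(c)$ is concentrated in degree $w$. So its cohomotopy vanishes outside cosimplicial degree $c-1$. This proves Theorem \ref{thm:examples}(2).

\subsection{The spectral Lie operad}

Now $\cQ$ is the cocommutative cooperad. Order the partitions of $\{1,\ldots,c\}$ by refinement, with the discrete partition $\hat{0}$ at the bottom and the indiscrete partition $\hat{1}$ at the top. Let $N_j$ be the set of chains $\hat{0} = \lambda_0 \leq \cdots \leq \lambda_j = \hat{1}$, together with a basepoint. These form a pointed simplicial $\Sigma_c$-set $N_\bullet$, and $\cQ^{\circ\bullet}(c)$ is its dual \cite{ching}.

We follow the strategy of Arone--Dwyer--Lesh \cite{ADL}, who compute Bredon homology of partition complexes by passing to fixed points of $p$-groups. Those fixed points are described in detail in \cite{ADL,AB}. We need only the following estimate.

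\begin{lemma}
\label{lem:partitions}
Let $H \leq \Sigma_c$ be a $p$-group and suppose that $c > p^s$ with $s \geq 1$. Then the reduced integral homology of $N_\bullet^H$ vanishes in degrees $\leq s$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be the lattice of $H$-invariant partitions. The $j$th reduced homology group of $N_\bullet^H$ is the $(j-2)$nd reduced homology group of the poset $\Lambda - \{\hat{0},\hat{1}\}$.

Let $\lambda$ be a coatom of $\Lambda$. Its set of blocks is an $H$-set with no nontrivial invariant partitions. If this $H$-set is not transitive, it has two elements. If it is transitive, its stabilizers are maximal subgroups of $H$, so it has $p$ elements. In either case $\lambda$ has at most $p$ blocks. A meet of at most $s$ coatoms therefore has at most $p^s < c$ blocks, and so it is not $\hat{0}$.

By the crosscut theorem \cite[Theorem 10.8]{bjorner}, $\Lambda - \{\hat{0},\hat{1}\}$ is homotopy equivalent to the simplicial complex of sets of coatoms whose meet is not $\hat{0}$. This complex contains the $(s-1)$-skeleton of the simplex on all coatoms. So its reduced homology vanishes in degrees $\leq s-2$.
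\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}(3)]
Let $S$ be a nonempty finite set of primes containing all those that are not invertible in $\cC$. Take $s \geq 1$ and $c > (\max S)^s$. Write $Z^\bullet$ for the pointed cotensor of $W^{\otimes c}$ with $N_\bullet$, so that $Q_c^\bullet(W) = Z^\bullet_{h\Sigma_c}$.

For $p \in S$ choose a Sylow $p$-subgroup $G_p \leq \Sigma_c$. The greatest common divisor $n$ of the indices $[\Sigma_c : G_p]$ is prime to every $p \in S$, so it is invertible in $\cC$. A suitable integral combination of transfers, followed by the projections, gives an equivariant composite
\[
\mathbb{S} \to \bigoplus_{p \in S} \Sigma^\infty_+(\Sigma_c/G_p) \to \mathbb{S}
\]
of underlying degree $n$. Tensoring with $Z^\bullet$ and taking homotopy orbits exhibits $Z^\bullet_{h\Sigma_c}$ as a retract of $\bigoplus_p Z^\bullet_{hG_p}$. So it suffices to show that $Z^\bullet_{hG}$ is $s$-acyclic for $G = G_p$.

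The groups $\pi^j[T,Z^\bullet_{hG}]$ are the reduced Bredon cohomology groups of the $G$-simplicial set $N_\bullet$. The coefficient system sends a finite $G$-set $I$ to $[T,((W^{\otimes c})^I)_{hG}]$. The reduced Bredon chains of $N_\bullet$ form a nonnegatively graded complex of projective coefficient systems, which is exact in degrees $\leq s$ by Lemma \ref{lem:partitions}. It therefore has a contraction in these degrees, and the cohomology vanishes there for all coefficients.
\end{proof}

\subsection{Formal cooperads}

\begin{proof}[Proof of Theorem \ref{thm:formal}]
By \eqref{eq:implications} we may assume that $\cO$ has good completion, and we must show that it is cobar-finite. Regard $\cQ$ as a cooperad in graded vector spaces. Let $V$ be a graded vector space that is infinite-dimensional in every degree. Form $A_0^\bullet \to E_0^\bullet$ for $Z = QV$; this is now a map of cosimplicial graded vector spaces.

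Map trivial coalgebras into the cofree resolutions of $Z$ and $\gamma Z$. This identifies $\Tot A_0^\bullet \to \Tot E_0^\bullet$ with the map $\prim^{\mathrm{nil}} Z \to \prim \gamma Z$, which is the nilcompletion of $\triv V$. It is an isomorphism by assumption, and $A_0^\bullet$ is split. Hence $\pi^j E_0^\bullet = 0$ for all $j>0$.

Put $H^j(c) = \pi^j\cQ^{\circ\bullet}(c)$. If $\cO$ is not cobar-finite, there is a least $s$ such that $H^s(e) \neq 0$ for infinitely many $e$, and $s \geq 1$. Choose $c_0$ such that $H^{s-1}(c) = 0$ for $c > c_0$. For each $e$ with $H^s(e) \neq 0$, choose a cocycle $z_e \in Q^s_e(V) \subseteq Q^s_e(Z)$ of internal degree zero that is nonzero in $\pi^s Q^\bullet_e(V)$. This is possible because $V^{\otimes e}$ contains the regular representation in every degree. The element $z_e$ has arity $e$ and total arity $e$. Since arity never exceeds total arity, $z_e$ is a cocycle of $A_0^\bullet$. So $z = \sum_e z_e$ is a cocycle of $E_0^\bullet$, and $z = dy$ for some $y$.

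The component $y_e$ of $y$ in total arity $e$ satisfies $dy_e = z_e$. The part of $y$ of arity $\leq c_0$ involves only finitely many total arities. We can therefore choose $e$, with $z_e \neq 0$, such that $y_e$ is concentrated in arities greater than $c_0$. If the lowest term of $y_e$ has arity $c<e$, then it is a cocycle in its layer. It is then a coboundary there, since $H^{s-1}(c) = 0$, and we can remove it without changing $dy_e$. After finitely many steps $y_e$ lies in $Q^{s-1}_e(V)$. This contradicts the choice of $z_e$.
\end{proof}

\section{Operads without good completion}
\label{sec:integral}

We prove Theorem \ref{thm:integral}. Following \cite[Section 13]{H}, consider the symmetric sequences $K_m = \tau_m\cO \circ_{\cO} \mathbf{1}$. The nilcompletion of $\triv V$ is the map
\[
V \to \varprojlim_m \bigoplus_{d \geq 1} D_d^{K_m}(V)
\]
that includes the summand $d=1$. We have $K_1 = \cQ$ and $K_m(d) = 0$ for $2 \leq d \leq m$. Also $K_{d-1}(d) \simeq \Sigma\cO(d)$, naturally in $\cO$. So the tower provides natural maps
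\[
\beta_d\colon \Sigma D_d^{\cO}(V) \to D_d^{\cQ}(V).
\]

\begin{lemma}
\label{lem:limone}
Let $\cC = \Mod_R$. If there is an $i$ such that $\pi_i\beta_d \neq 0$ for infinitely many $d$, then $\triv V$ is not nilcomplete.
\end{lemma}
\begin{proof}
Put $G_m = \bigoplus_{d \geq 2} \pi_i D_d^{K_m}(V)$, and let $I_m$ be the image of $G_m$ in $G_1$. For infinitely many $d$ there is a nonzero $g_d \in I_{d-1}$ lying in the $d$th summand. The series $\sum_d g_d$ converges in $\varprojlim_m G_1/I_m$. Its sum does not come from $G_1$, because $I_m$ has no components in the summands $d \leq m$. So $\varprojlim^1 I_m \neq 0$, and hence $\varprojlim^1 G_m \neq 0$. By the Milnor sequence, the cofiber of the nilcompletion has nonzero $\pi_{i-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integral}]
We first work in spectra, with $V = \mathbb{S}^{-1}$ and $p$ an odd prime. We will find a homotopy class in the source of $\beta_p$ whose image is nonzero in mod $p$ homology. Its degree will be $-1$ for $\mathbf{E}_n$ and $-2$ for the Lie operad, independently of $p$.

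We use the following calculation of F.~Cohen \cite[Part III]{CLM}. The homology of $\mathrm{Conf}_p(\mathbb{R}^2)/\Sigma_p$ with coefficients in the mod $p$ sign representation vanishes below degree $p-2$, and in that degree it maps nontrivially to the homology of $\Sigma_p$. By the Thom isomorphism and the Hurewicz theorem, there is a class
\[
z \in \pi_{-2}D_p^{\mathbf{E}_2}(V)
\]
whose image in $H_{-2}(D_p^{\Com}(V);\mathbb{F}_p)$ is nonzero.

For any $\cO$, let $J$ be the fiber of $K_{p-1}(p) \to K_1(p)$, so that the fiber of $\beta_p$ is $J(V) = (J \otimes V^{\otimes p})_{h\Sigma_p}$. The tower $\{K_m\}$ gives $J$ a finite filtration with layers
\[
\bigoplus_{\lambda} \cO(m) \otimes \bigotimes_{b \in \lambda} \cQ(b), \qquad 2 \leq m \leq p-1,
\]
where $\lambda$ runs over the partitions of $\{1,\ldots,p\}$ into $m$ blocks. No $p$-cycle fixes such a partition, so its stabilizer has order prime to $p$. For the commutative and Lie operads, $J$ is therefore built from finitely many cells $\Sigma^j\Sigma^\infty_+(\Sigma_p/H)$ with $|H|$ prime to $p$. After localization at $p$, such a cell contributes a retract of $\mathbb{S}^{j-p}$ to $J(V)$.

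For $\cO = \Com$, the term $\cQ(b)$ has cells in dimensions at most $|b|-1$, so $j \leq p-2$. Thus $H_{-1}(J(V);\mathbb{F}_p) = 0$, and $\beta_p$ is injective on $H_{-1}(-;\mathbb{F}_p)$. By naturality along $\mathbf{E}_2 \to \mathbf{E}_n \to \Com$, the image of $\Sigma z$ is a class of the required kind for every $2 \leq n \leq \infty$.

For the spectral Lie operad, $\cQ(b) = \mathbb{S}$ and $\cO(m)$ has cells in dimensions from $1-m$ to $-1$. So $2-p \leq j \leq -1$. The group $\pi_{-3}J(V)_{(p)}$ is then built from subquotients of the $p$-local stable stems in degrees from $p-2$ to $2p-5$. These all vanish, since the first nonzero positive stem is in degree $2p-3$. The target of $\beta_p$ is $D_p^{\Com}(V)$. Hence some multiple of the image of $z$, by an integer prime to $p$, lifts along $\beta_p$. The lift is the required class.

Now extend scalars to $R$. If $p$ is not a unit in $\pi_0 R$, then $\pi_0 R/p$ is a nonzero $\mathbb{F}_p$-algebra. A class with nonzero image in mod $p$ homology has nonzero image in homology with coefficients in $\pi_0 R/p$, and hence in $R$-homology. So Lemma \ref{lem:limone} applies to $\Sigma^{-1}R$.
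\end{proof}

\section{The conjecture of Francis--Gaitsgory}
\label{sec:example}

The counterexample of \cite{H} shows that $\indec^{\mathrm{nil}}$ is not fully faithful on pronilpotent algebras. We conclude by showing that it also misses some conilpotent coalgebras, and that passing to towers does not help.

\begin{proof}[Proof of Proposition \ref{prop:example}]
Let $V$ be spanned by an element $x$ of degree $0$ and an element $y$ of degree $-1$. Give the free nonunital associative algebra on $V$ the differential
\[
dx = xyx, \qquad dy = 0.
\]
Then $d^2x = (xyx)yx - xy(xyx) = 0$. Filter by word length and complete. The differential vanishes on the associated graded, so the result is an adic algebra $A$. Let $Y = \Phi(A)$; its underlying object is $V$.

We give $x$ \emph{weight} $1$ and $y$ weight $-1$. The differential preserves weight, so all our constructions lift to weight graded complexes. In $D_n^{\cQ}(V) = \Sigma^{n-1}V^{\otimes n}$, a word with $a$ letters $x$ and $b$ letters $y$ has degree $a-1$ and weight $a-b$. It has the degree and weight of $x$ or $y$ only if $n = 1$. Hence $\delta_n = 0$ for $n \geq 2$. By Theorems \ref{thm:main} and \ref{thm:examples}, $Y$ is conilpotent.

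Put $\cP = \tau_3\cO$. The functor $\indec$ commutes with extension along $\cO \to \cP$ \cite[proof of Corollary 10.3]{H}. So the image of $Y$ in $\Dp_{B\cP}(\Mod_k)$ corresponds to the adic $\cP$-algebra $\cP \circ_{\cO} A$. The natural map from this algebra to the quotient $A_3$ of $A$ by the words of length at least four is an isomorphism, as one sees on the associated graded.

Suppose that $Y$ is weakly conilpotent. Then $A_3 \simeq \ad X$ for some $\cP$-algebra $X$, by Theorem \ref{thm:adic}. Every $\cP$-algebra is nilcomplete, so $X \simeq F^1 A_3$. The projection $F^1A_3 \to \triv(\gr^1 A_3) = \triv V$ is then the unit $X \to \triv \cot_{\cP} X$. So its adjoint
\begin{equation}
\label{eq:cot}
\cot_{\cP}(F^1 A_3) \to V
\end{equation}
is an isomorphism.

Let $\overline{A}$ be the quotient of $F^1A_3$ by the words containing $xx$ or $yy$. It is a differential graded $\cP$-algebra with basis $x$, $y$, $xy$, $yx$, $xyx$, $yxy$. Its homology is spanned by $y$, $xy$, $yx$ and $yxy$, all of weight $\leq 0$. The object $\cot_{\cP}\overline{A}$ is a colimit of tensor powers of $\overline{A}$, so its homology also lies in weights $\leq 0$. The projection $F^1A_3 \to \triv(kx)$ factors through $\overline{A}$. Since $x$ has weight $1$, the composite of \eqref{eq:cot} with $V \to kx$ is zero. This is a contradiction, so $Y$ is not weakly conilpotent.

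Every coalgebra in the image of $\indec$ is weakly conilpotent, by the compatibility with $\cO \to \tau_n\cO$ used above. So $Y$ is not in the image of $\indec^{\mathrm{nil}}$.
\end{proof}

\end{document}
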